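# Modularity of Donaldson–Thomas invariants of surfaces in Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The S-duality conjecture predicts that Donaldson–Thomas invariants of two-dimensional sheaves on a Calabi–Yau threefold, in an irreducible divisor class, are the coefficients of a vector-valued modular form. We prove this whenever the linear system satisfies a dimension inequality. The Picard rank is arbitrary, and no restriction is placed on the types of singularities of the supporting surfaces. We verify the inequality, and hence the conjecture in the primitive class, for all thirteen hypergeometric families. The Maldacena–Strominger–Witten growth formula follows.

## 1. Introduction

Throughout, $X$ is a smooth complex projective threefold with $K_X\cong\mathcal O_X$ and $H^1(\mathcal O_X)=0$.

Li and Qin [LQ] computed generating series of rank two Donaldson–Thomas (DT) invariants for special values of $c_1$ and $c_2$, and left general Chern classes open. Feyzbakhsh and Thomas [FT2] later expressed the invariants of every positive rank through counts of two-dimensional sheaves. Their theorem is now unconditional [U1, U2]. The main conjecture about these counts is S-duality [MSW, GSY, DM]: the series obtained by summing over all $\mathrm{ch}_2$ and $\mathrm{ch}_3$ should be modular for an irreducible divisor class, and mock modular otherwise.

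### Results

Let $L$ be a line bundle such that every member of $P=|L|$ is integral, and the general member $i:S\hookrightarrow X$ is smooth with $H^1(\mathcal O_S)=0$. Put $h=\dim P=p_g(S)$ and $\chi=\chi_{\rm top}(S)$.

Let $\Lambda\subset H^2(S,\mathbb Z)/\mathrm{tors}$ be the saturation of the image of $H^2(X,\mathbb Z)$. Put $\rho=\operatorname{rk}\Lambda$ and $D=\Lambda^\vee/\Lambda$. If $L$ is ample, then $\rho=b_2(X)$.

For $\beta\in\Lambda^\vee$ and $m\in\frac12(\beta^2-\beta\cdot L)+\mathbb Z$, let $M(\beta,m)$ be the moduli space of pure sheaves with determinant $L$ and Chern character
$$\Big(0,\ L,\ i_*\beta-\tfrac12L^2,\ \tfrac12(\beta^2-\beta\cdot L)+\tfrac16L^3-m\Big).\tag{1.1}$$
These are rank one torsion-free sheaves on members of $P$, so they are stable and $M(\beta,m)$ is projective. Let $\mathrm{DT}(\beta,m)$ be the degree of its virtual class [Th]. With $e(x)=e^{2\pi ix}$ and $q=e(\tau)$, put
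$$Z_\beta(\tau)=\sum_m\mathrm{DT}(\beta,m)\,q^{m-\chi/24}.$$

Let $\Delta\subset P$ be the set of singular members. For $s\in P$, let $p(s)$ be the geometric genus of a resolution $\tilde S_s$ of the member $S_s$.

**Definition.** Such an $L$ is *δ-regular* if every irreducible subvariety $\Sigma\subset\Delta$ satisfies $\dim\Sigma<p(s)$ for general $s\in\Sigma$.

The weak inequality $\dim\Sigma\le p(s)$ always holds, because tangent vectors to $\Sigma$ at a general point give holomorphic 2-forms on $\tilde S_s$. So the definition excludes only the case of equality. The name is borrowed from Ngô's inequality for abelian fibrations. The condition is automatic if all members have at worst rational double points, since then $p(s)=h$.

**Theorem A.** *Suppose that $(X,L)$ is δ-regular, or deforms to a δ-regular pair. Then $Z_\beta$ depends only on the class of $\beta$ in $D$, and $\mathrm{DT}(\beta,m)=0$ for $m<0$. The series converge on the upper half-plane and satisfy*
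$$Z_\beta(\tau+1)=e\Big(\frac{\beta^2-\beta\cdot L}{2}-\frac{\chi}{24}\Big)Z_\beta(\tau),$$
$$Z_\beta(-1/\tau)=\frac{(-1)^h(-i\tau)^{-1-\rho/2}}{\sqrt{|D|}}\sum_{\beta'\in D}e(-\beta\cdot\beta')\,Z_{\beta'}(\tau).$$

This is the predicted weight and multiplier system (see [AFKPS]). Since the weight is negative, the finitely many invariants with $m<\chi/24$ determine all the others.

**Theorem B.** *The class $\mathcal O(1)$ is δ-regular on the general member of each of the following families of weighted complete intersections:*
$$X_5(1^5),\ X_6(1^4,2),\ X_8(1^4,4),\ X_{10}(1^3,2,5),\ X_{3,3}(1^6),\ X_{4,2}(1^6),\ X_{3,2,2}(1^7),\ X_{2,2,2,2}(1^8),$$
$$X_{4,3}(1^5,2),\ X_{4,4}(1^4,2^2),\ X_{6,2}(1^5,3),\ X_{6,4}(1^3,2^2,3),\ X_{6,6}(1^2,2^2,3^2).$$
*Hence Theorem A holds for every smooth threefold in these families.*

The family $X_{4,2}$ is the first example of [LQ].

**Corollary C.** *In Theorem A, put $c=\chi/24$ and $\mathsf t=|H^2(S,\mathbb Z)_{\rm tors}|$. As $m\to\infty$,*
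$$\mathrm{DT}(\beta,m)\sim\frac{2\pi\,\mathsf t\,(h+1)}{\sqrt{|D|}}\Big(\frac{c}{m-c}\Big)^{1+\rho/4}I_{2+\rho/2}\Big(4\pi\sqrt{c(m-c)}\Big),$$
*where $I$ is the modified Bessel function. In particular $\log\mathrm{DT}(\beta,m)\sim2\pi\sqrt{\chi m/6}$, which is the black hole entropy formula of [MSW].*

### Previous work

Göttsche's formula [Gö] settles the case of a rigid smooth surface. Gholampour and Sheshmani [GS] treated fibre classes of K3 fibrations, using [MP]. Toda [To] proved modularity of unweighted Euler characteristics of Hilbert schemes of surfaces with $A_n$ singularities. For most hypergeometric threefolds, finitely many coefficients were computed by wall-crossing and matched with modular forms in [AFKPS].

The strongest previous result I know is in Sheshmani's preprints [Sh] of November–December 2026, on the hyperplane class of the quintic. Part II reduces the conjecture to an identity with a period series. Part III, which studies Behrend weights on singular sections, is stated to prove that identity. The constructions there are described as general, and the result is worked out for the quintic. I claim no novelty for $X_5$ and do not use [Sh].

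What is new here is the general theorem, which allows non-rational and non-isolated singularities, and the other twelve cases of Theorem B. I do not treat reducible classes, or irreducible classes in which the equality $\dim\Sigma=p(s)$ persists under deformation.

### Method

The idea that S-duality should come from Noether–Lefschetz theory and Kudla–Millson forms is not new; see [MP, FT1, Ga]. The obstacle is the singular surfaces. We never compute their contribution.

Instead we perturb the Noether–Lefschetz equation $\gamma^{0,2}=0$ to $\gamma^{0,2}=\xi$, for a small generic $C^\infty$ section $\xi$ of $T^*P$. By δ-regularity, the solutions stay away from $\Delta$ (§2). We then perturb the period map so that the Kudla–Millson form vanishes identically near $\Delta$, which shows that the numbers of solutions are modular (§3). Finally we realize the perturbation by twisted sheaves and recover the DT invariants (§4).

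## 2. Hodge theory across the discriminant

DT invariants are deformation invariant [Th], so we assume until §6 that $L$ is δ-regular.

Let $\pi:\mathcal S\to P$ be the universal surface and $U=P\setminus\Delta$. For every $s$ we have $H^1(\mathcal O_{S_s})=H^2(X,L^{-1})=0$. A volume form on $X$ gives
$$\pi_*\omega_{\mathcal S/P}=T_P,\qquad R^2\pi_*\mathcal O_{\mathcal S}=\Omega_P .$$
Write $\omega_v$ for the 2-form attached to $v\in T_sP$. Write $c^{0,2}\in T_s^*P$ for the image of a class $c\in H^2(S_s,\mathbb R)$. Put
$$|v|_s^2=\tfrac12\int_{S_s^{\rm reg}}\omega_v\wedge\bar\omega_v\in[0,\infty].$$
This is finite exactly when $\omega_v$ is holomorphic on $\tilde S_s$. It is lower semicontinuous on $TP$, by Fatou's lemma. It therefore dominates some smooth metric on $TP$.

Let $Q_s\subset H^2(\tilde S_s,\mathbb R)$ be the space of classes $\operatorname{Re}\omega_v$ with $|v|_s<\infty$. It has dimension $2p(s)$, and $(\operatorname{Re}\omega_v)^2=|v|_s^2$.

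Let $\mathcal H\subset R^2\pi_*\mathbb Q$ be the constructible subsheaf of classes orthogonal to $H^2(X,\mathbb Q)$. The pullback of $c\in\mathcal H_{s,\mathbb R}$ to $\tilde S_s$ splits as $c^++c^-$, with $c^+\in Q_s$ and $c^-$ of type $(1,1)$. By the Hodge index theorem,
$$c^2=|c^+|^2-|c^-|^2,\tag{2.1}$$
where $|\cdot|$ is the Hodge norm. For a local section $c$, the number $c^2$ is locally constant.

Every $x\in Q_s$ has a *pure lift*, meaning a class $c\in\mathcal H_{s,\mathbb R}$ with $c^+=x$ and $c^-=0$. Indeed, $x$ vanishes on all curves in $\tilde S_s$. So it descends to $S_s$ by the Mayer–Vietoris sequence of the resolution.

**Lemma 2.1.** *Let $c$ be a local section of $\mathcal H_{\mathbb R}$, and write $c^+(s)=\operatorname{Re}\omega_{v(s)}$. Then $v(s)\in T_sP$ and the norms $|c^\pm(s)|$ are continuous in $s$, including along $\Delta$.*

*Proof.* The function $\lambda_s(v)=\operatorname{Re}\langle c^{0,2}(s),v\rangle$ is continuous on $TP$. When $|v|_s<\infty$ it equals $c^+\cdot\operatorname{Re}\omega_v$. So $v(s)$ is the unique minimizer of $|v|_s^2-2\lambda_s(v)$, and the minimum is $-|c^+(s)|^2$. Since $|v(s)|_s^2=\lambda_s(v(s))$, the vectors $v(s)$ are locally bounded.

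Let $s_j\to s_0$ with $v(s_j)\to v_\infty$. Lower semicontinuity gives
$$-|c^+(s_0)|^2\le|v_\infty|_{s_0}^2-2\lambda_{s_0}(v_\infty)\le-\limsup|c^+(s_j)|^2.$$
If $c^+(s_0)=0$, then $|c^+(s_j)|\to0$ and $v_\infty=0$. If $c^-(s_0)=0$, then (2.1) gives $|c^+(s_j)|^2\ge c^2=|c^+(s_0)|^2$. So the norms converge and $v_\infty$ is the minimizer $v(s_0)$.

Near $s_0$, every $c$ is a sum of sections of these two kinds. This gives the continuity of $v$ and $|c^+|$. That of $|c^-|$ follows from (2.1). ∎

Fix an algebraic Whitney stratification of $P$ with connected strata and open stratum $U$. Choose it so that, over each stratum, $\mathcal H$ is locally constant and $\mathcal S$ has a simultaneous resolution. Along a stratum $\Sigma$, the function $p$ has a constant value $p(\Sigma)$, the spaces $Q_s$ form a smooth bundle, and pure lifts can be chosen smoothly. By δ-regularity,
$$\dim_{\mathbb R}\Sigma\le2p(\Sigma)-2\qquad\text{for }\Sigma\subset\Delta.\tag{2.2}$$

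Over $U$ put $V=\Lambda^\perp$, so that $\mathcal H=V_{\mathbb Q}$. This lattice has rank $\chi-\rho-2$ and positive index $2h$. It is even, because $K_S=L|_S$ lies in $\Lambda$. Its discriminant group is $D$.

For $\gamma\in H^2(S_s,\mathbb Z)$, let $\gamma_\Lambda$ and $\gamma_V$ be its orthogonal projections, and put $\gamma^\pm=(\gamma_V)^\pm$. Define the covering space
$$\mathbb L_{\beta,k}=\{(s,\gamma):\ s\in U,\ \gamma_\Lambda=\beta,\ \gamma_V^2=-2k\}\longrightarrow U.$$
Here $k\in\frac12(\beta^2-\beta\cdot L)+\mathbb Z$, and
$$|\gamma^-|^2=|\gamma^+|^2+2k.\tag{2.3}$$

Let $\xi$ be a $C^\infty$ section of $T^*P$. Define $\xi_s\in Q_s$ by $\xi_s\cdot\operatorname{Re}\omega_v=\operatorname{Re}\langle\xi(s),v\rangle$. Its norm is bounded by a fixed multiple of $\sup|\xi|$. Call $\xi$ *generic* if:

- **(G1)** The section $\gamma^{0,2}-\xi$ on each $\mathbb L_{\beta,k}$ is transverse to zero.
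- **(G2)** For no $s\in\Delta$ is there a linear form $\ell:\mathcal H_s\to\mathbb Q$ such that $\ell(c)=\xi_s\cdot c^+$ for all $c\in\mathcal H_{s,\mathbb R}$ with $c^-=0$.

There are arbitrarily small generic sections. Indeed, locally on a stratum $\Sigma\subset\Delta$, each $\ell$ composed with a smooth pure lift gives a section of $Q^*$. There are countably many of these, and $\operatorname{rk}Q>\dim_{\mathbb R}\Sigma$. Apply Sard's theorem to a finite-dimensional space of sections $\xi$ spanning every fibre of $T^*P$.

**Lemma 2.2.** *Let $\xi$ be generic and fix $(\beta,k)$. For some $\epsilon_0>0$, the subset of $\mathbb L_{\beta,k}$ where $|\gamma^+-\xi_s|\le\epsilon_0$ is compact.*

*Proof.* On such a subset the Hodge norm of $\gamma_V$ is bounded, by (2.3). So the subset is proper over $U$. If the lemma fails, there are points $(s_j,\gamma_j)$ with $s_j\to s_0\in\Delta$ and $|\gamma_j^+-\xi_{s_j}|\to0$.

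For $c\in\mathcal H_{s_0}$, the rational numbers $\gamma_j\cdot c$ have bounded denominators. They are bounded by Lemma 2.1. After passing to a subsequence, they are the values of one linear form $\ell$, independent of $j$.

Now let $c$ be real with $c^-(s_0)=0$. Lemma 2.1 gives
$$\ell(c)=\gamma_j^+\cdot c^+(s_j)+\gamma_j^-\cdot c^-(s_j)\longrightarrow\xi_{s_0}\cdot c^+(s_0).$$
This contradicts (G2). ∎

So $\gamma^{0,2}-\xi$ has finitely many zeros on $\mathbb L_{\beta,k}$. Let $\mathrm{NL}_\xi(\beta,k)$ be their signed number, using the complex orientations. It depends on $\beta$ only modulo $\Lambda$.

## 3. The perturbed Noether–Lefschetz numbers are modular

Choose Mather control data [Ma]. These give smooth retractions $r_\Sigma$ from a neighbourhood of each stratum $\Sigma$ onto $\Sigma$. When $\Sigma\subset\overline{\Sigma'}$, we have $r_\Sigma r_{\Sigma'}=r_\Sigma$ wherever both sides are defined.

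On a small neighbourhood $W$ of $s_0\in\Sigma$, each stalk $\mathcal H_{r_\Sigma(s)}$ equals $\mathcal H(W)$. It therefore maps to $\mathcal H_s$, preserving the intersection form.

**Lemma 3.1.** *Let $0<\epsilon<1$. There are subspaces $Q'_s\subset\mathcal H_{s,\mathbb R}$ and linear forms $\xi'_s$ on them, smooth along each stratum, with the following properties.*

*(a) The map $c\mapsto c^+$ is an isomorphism $Q'_s\to Q_s$. For $0\ne c\in Q'_s$,*
$$|c^-|<\epsilon|c^+|,\qquad|\xi'_s(c)-\xi_s\cdot c^+|<\epsilon|c^+|.$$

*(b) Each point of a stratum $\Sigma$ has a neighbourhood on which $Q'_s$ contains $Q'_{r_\Sigma(s)}$ and $\xi'_s$ extends $\xi'_{r_\Sigma(s)}$.*

*Proof.* Encode the data by the inverse map $j_s:Q_s\to\mathcal H_{s,\mathbb R}$ and the form $\xi'_s\circ j_s$. In these terms (a) is a convex condition. Containing a given vector, with a given value of $\xi'_s$ on it, is an affine condition. So local solutions on a stratum can be glued by partitions of unity.

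We construct the data in order of increasing dimension. Suppose they are given on the frontier of a stratum $\Sigma_1$. It suffices to prove the following claim.

*Each $s_0\in\overline{\Sigma}_1$ has a neighbourhood $W$ with data on $\Sigma_1\cap W$ that satisfy (a), and satisfy (b) at every frontier point in $W$.*

We use descending induction on the dimension of the stratum $\Sigma$ containing $s_0$. If $\Sigma=\Sigma_1$, take a smooth pure lift and $\xi'_s(c)=\xi_s\cdot c^+$.

Otherwise choose $W$ so small that two things hold. First, the given data on the frontier extend those at $r_\Sigma(s)$ throughout $W$. Second, $(Q'_{r_\Sigma(s)},\xi'_{r_\Sigma(s)})$ satisfies the inequalities in (a) at the point $s$, for every $s\in W$. The second is possible by Lemma 2.1. We seek data such that
$$(Q'_s,\xi'_s)\text{ extends }(Q'_{r_\Sigma(s)},\xi'_{r_\Sigma(s)})\quad\text{for all }s\in\Sigma_1\cap W.\tag{$*$}$$

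Near a point of $\Sigma_1\cap W$, condition $(*)$ prescribes the data on a smooth subbundle of $Q$. On its orthogonal complement use a pure lift and the form $\xi_s\cdot c^+$. The inequalities in (a) persist.

Near a point of $W$ in a frontier stratum $\Sigma'\ne\Sigma$, use the data supplied by the descending induction. They satisfy $(*)$ near that point, since $r_\Sigma r_{\Sigma'}=r_\Sigma$.

Glue these solutions by a partition of unity on $W\setminus\Sigma$. The result satisfies (b) at the frontier points off $\Sigma$. It satisfies (b) along $\Sigma$ by $(*)$. ∎

Let $\mathcal M$ be the finite-dimensional space of holomorphic modular forms $(\Theta_\beta)_{\beta\in D}$ of weight $w=\frac12\operatorname{rk}V$ for the Weil representation of $V(-1)$. Explicitly,
$$\Theta_\beta(\tau+1)=e\big(\tfrac{\beta^2-\beta\cdot L}{2}\big)\Theta_\beta(\tau),\qquad
\Theta_\beta(-1/\tau)=\frac{(-1)^h(-i\tau)^w}{\sqrt{|D|}}\sum_{\beta'}e(-\beta\cdot\beta')\Theta_{\beta'}(\tau).\tag{3.1}$$

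**Proposition 3.2.** *Let $\xi$ be generic and $k_0\ge0$. There is a form $\Theta\in\mathcal M$ such that the coefficient of $q^k$ in $\Theta_\beta$ is $\mathrm{NL}_\xi(\beta,k)$, for all $\beta$ and all $0\le k\le k_0$.*

*Proof.* Apply Lemma 3.1 and put $E=Q'|_U$. This is a smooth maximal positive subbundle of the flat bundle $V_{\mathbb R}$. Give it the induced metric and the projected connection $\nabla$. Orient it by $E\cong E^*\cong Q^*\cong T^*U$. Regard $\xi'$ as a section of $E$, and let $\gamma_E$ be the projection of $\gamma$ to $E$.

Let $\mathrm{Th}$ be the Mathai–Quillen Thom form of $E$, with Gaussian factor $e^{-2\pi|u|^2}$. Put $y=\operatorname{Im}\tau$. We use the theorem of Kudla and Millson [KM], in the form given in [Br]: the closed $2h$-forms
$$\theta_\beta(\tau)=\sum_{\gamma_\Lambda=\beta}(\sqrt y\,\gamma_E)^*\mathrm{Th}\cdot q^{-\gamma_V^2/2}$$
satisfy (3.1). This is an identity on the Grassmannian of oriented maximal positive subspaces, so it applies to any smooth $E$.

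*Step 1: vanishing near $\Delta$.* Take a smooth path $(y,t)$ in $\mathbb R_{>0}\times[0,1]$, parametrized by an interval $J$. Consider the section $u=\sqrt y(\gamma_E-t\xi')$ on $\mathbb L_{\beta,k}\times J$.

Near a point of a stratum $\Sigma\subset\Delta$, property (b) lets us choose local orthonormal frames $e_1,\dots,e_{2h}$ of $E$ whose first $2p(\Sigma)$ vectors are pulled back from a frame of $Q'|_\Sigma$. For $a\le2p(\Sigma)$, both $e_a$ (in a flat trivialization) and $u\cdot e_a$ are functions on $\Sigma\times J$.

The form $u^*\mathrm{Th}$ is a function times a sum of products of the forms
$$(\nabla u)_a=d(u\cdot e_a)-u\cdot de_a,\qquad R_{ab}=\pm(de_a)^\perp\cdot(de_b)^\perp,$$
where each index occurs exactly once in each product. Here $R$ is the curvature, and $\perp$ denotes projection to $E^\perp$.

Hence $u^*\mathrm{Th}$ lies in the $2p(\Sigma)$-th power of the ideal generated by the 1-forms from $\Sigma\times J$. By (2.2), $\dim_{\mathbb R}(\Sigma\times J)<2p(\Sigma)$. So $u^*\mathrm{Th}$ vanishes over a neighbourhood of $\Delta$, and this neighbourhood does not depend on $\gamma$ or on the path.

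*Step 2: the modular form.* By Step 1, $\theta_\beta$ has compact support in $U$. So $\Theta_\beta=\int_U\theta_\beta$ converges and satisfies (3.1). By Step 1 and Stokes' theorem, the numbers
$$a_{\beta,k}=\int_{\mathbb L_{\beta,k}}\big(\sqrt y(\gamma_E-t\xi')\big)^*\mathrm{Th}$$
are independent of $y$ and $t$. All sums over $\gamma$ here converge locally uniformly, by Gaussian decay.

Taking $t=0$ gives $\Theta_\beta=\sum_k a_{\beta,k}q^k$. For $k<0$ we have $|\gamma_E|^2\ge-2k$, and letting $y\to\infty$ gives $a_{\beta,k}=0$. Thus $\Theta\in\mathcal M$.

*Step 3: its coefficients.* Let $0\le k\le k_0$. Under $E\cong Q^*$, property (a) shows that $\gamma_E-\xi'$ differs from $\gamma^+-\xi_s$ by a vector of norm at most $\epsilon(1+|\gamma^-|)$.

Choose $\epsilon$ small in terms of $\xi$ and $k_0$. By (2.3), every zero of the linear homotopy between these two sections then lies in the compact set of Lemma 2.2. So $\gamma_E-\xi'$ has compact zero set, with total Euler number $\mathrm{NL}_\xi(\beta,k)$. Taking $t=1$ and $y\to\infty$ shows that $a_{\beta,k}$ equals this Euler number. ∎

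## 4. DT invariants are perturbed Noether–Lefschetz numbers

Fix $(\beta,m)$ and put $M=M(\beta,m)$. Let $\operatorname{Div}:M\to P$ be the support map. This section proves the following.

**Proposition 4.1.** *For every sufficiently small generic $\xi$,*
$$\mathrm{DT}(\beta,m)=\sum_{n\in\mathbb Z,\ 0\le n\le m}\chi_{\rm top}(S^{[n]})\,\mathrm{NL}_\xi(\beta,m-n).$$

### 4.1. A family of gerbes

Nonzero classes in $H^2(\mathcal O_{S_s})$ do not extend to $X$. They do extend to open neighbourhoods of $S_s$, which are again Calabi–Yau. We arrange this in families.

Let $B$ be the affine variety of pairs consisting of a point of $P$ and a hyperplane not containing it. Orthogonal complements give a $C^\infty$ section $\sigma:P\to B$. Let $\mathcal S_B\subset X\times B$ be the pullback of $\mathcal S$.

For each $s$, solving a Poisson equation gives a function on $X$ whose Kähler Laplacian is positive along $S_s$. A partition of unity on $P$ then gives a function on $X\times B$ whose Laplacian in the $X$ direction is positive along $\mathcal S_B$. Add a sufficiently convex strictly plurisubharmonic exhaustion of $B$. The sum exhausts $\mathcal S_B$, and its Levi form has at most two nonpositive eigenvalues there.

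Thus $\mathcal S_B$ is strongly 3-complete. By [De], a strongly $r$-complete subvariety has a strongly $r$-complete neighbourhood. Let $\mathcal X\subset X\times B$ be such a neighbourhood of $\mathcal S_B$, with fibres $X_b$. By [AG], $H^3(\mathcal X,\mathcal O(-\mathcal S_B))=0$. So there are classes $\alpha_1,\dots,\alpha_l\in H^2(\mathcal X,\mathcal O)$ whose restrictions to $\mathcal S_B$ generate the pullback of $\Omega_P$ to $B$.

Put $A=B\times\mathbb C^l$. For $z=(b,a)\in A$, put $\alpha_z=\sum a_j\alpha_j|_{X_b}$. Let $Y\subset A\times P$ be the open set where $S_s\subset X_b$ and the $\alpha_j$ span $H^2(\mathcal O_{S_s})$. It contains the compact real submanifold
$$\Gamma=\{(\sigma(s),0,s):s\in P\}.$$
Restriction defines a holomorphic submersion
$$\mathrm{res}:Y\to T^*P,\qquad(z,s)\mapsto\alpha_z|_{S_s}.$$

Choose Čech representatives of the $\alpha_j$. We consider coherent analytic sheaves on $X_b$, with compact support, twisted by $\exp(2\pi i\alpha_z)$. We use four standard facts.

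1. The additive cocycles are $C^\infty$ coboundaries. So these sheaves have classes in compactly supported topological K-theory. Their Chern characters lie in $H^*(X,\mathbb Q)$, are locally constant in flat families, and satisfy Riemann–Roch for embeddings.
2. By the exponential sequence, an $\alpha$-twisted line bundle of topological class $\gamma$ exists exactly when $\gamma^{0,2}=\alpha$. This fixes our sign convention.
3. Purity and the support divisor are local notions, so twisting does not affect them.
4. For two sheaves with the same twist, $R\mathcal Hom$ is an untwisted complex with compact support. So Grauert's theorem applies to it in families.

### 4.2. The moduli space

**Lemma 4.2.** *Let $F\in M$ and $z_0=(b,0)$, with $\operatorname{Div}F\subset X_b$. There is an analytic germ $T\to A$ carrying a flat family of twisted sheaves that is a formally universal deformation of $(z_0,F)$.*

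*Proof.* We apply Kuranishi's method to Block's curved superconnections [Bl]. Let $(E^\bullet,d)$ be a finite resolution of $F$ by vector bundles on $X$. Let $W\Subset X_b$ be a smoothly bounded neighbourhood of the support. For $z$ near $z_0$, the gerbe is represented near $\overline W$ by a $\bar\partial$-closed $(0,2)$-form $\kappa_z$. This form is holomorphic in $z$ and vanishes for $a=0$.

Let $\mathfrak g$ be the Banach dg algebra of continuous $\mathcal End(E^\bullet)$-valued $(0,*)$-forms on $\overline W$ with continuous $\bar\partial$. Its differential is $\mathsf D=\bar\partial+[d,\cdot\,]$.

Since $E^\bullet$ is exact off the support, there is a smooth $\eta\in\mathfrak g^{-1}$ such that $1-\mathsf D\eta$ has compact support in $W$. Multiplication by $1-\mathsf D\eta$ maps $\mathfrak g$ to the analogous complex on $X$, and is a bounded homotopy inverse to restriction. On $X$, the homotopy from Hodge theory has order $-1$, so it is bounded in our norms. The identity of $\mathfrak g$ is therefore boundedly homotopic to an operator of finite rank. It follows that there is a bounded contraction
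$$1=\mathsf H+\mathsf D\mathsf K+\mathsf K\mathsf D,\qquad\operatorname{im}\mathsf H\cong\operatorname{Ext}^*(F,F).$$

For small $u_1\in\operatorname{Ext}^1(F,F)$, the implicit function theorem solves $u=u_1+\mathsf K(\kappa_z-u^2)$. Let $T\subset A\times\operatorname{Ext}^1(F,F)$ be defined by $\mathsf H(\kappa_z-u^2)=0$. Since $\kappa_z$ is closed and central, the element $x=\kappa_z-u^2-\mathsf Du$ satisfies $x=\mathsf K[x,u]$ on $T$. So $x=0$, that is,
$$\mathsf Du+u^2=\kappa_z.\tag{4.1}$$

Next we turn $u$ into a sheaf. On a small ball write $\kappa_z=\bar\partial\mu_z$. Then $u-\mu_z$ satisfies the uncurved Maurer–Cartan equation. Henkin's operator gives a bounded contraction $\mathsf K_0$ of the $\bar\partial$-complex on the ball onto the holomorphic sections.

The operator $\mathsf K_0\mathsf D$ is unipotent on $\operatorname{im}\mathsf K_0$. So the implicit function theorem gives a gauge transformation, holomorphic on $T$, taking $u-\mu_z$ to a small element $u'$ with $\mathsf K_0u'=0$. Its component of form degree $j\ge1$ satisfies
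$$u'^{(j)}=-\mathsf K_0\big((d+u')^2\big)^{(j+1)}.$$
For $j=3,2,1$ in turn, the right side is $0$, $-\mathsf K_0[u'^{(1)},u'^{(2)}]$ and $-\mathsf K_0(u'^{(1)}u'^{(1)})$. Since $u'$ is small, these components vanish.

Thus $d+u'$ is a holomorphic differential deforming $d$, and it resolves a $T$-flat coherent sheaf on the ball. These sheaves glue with twist $\exp(2\pi i\alpha_z)$.

Conversely, over an Artinian base every twisted deformation comes from a solution of (4.1), unique up to gauge. One obtains it by lifting the differential of the Dolbeault resolution $A^{0,*}(E^\bullet)$ order by order. The Kuranishi family is a hull for solutions modulo gauge. It is formally universal because $F$ is simple. ∎

**Lemma 4.3.** *There are an open neighbourhood $Y'$ of $\Gamma$ in $Y$ and a Hausdorff complex space $N$ parametrizing pairs $(z,F)$, where $F$ is a pure $\alpha_z$-twisted sheaf of character (1.1), such that:*

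1. *A flat family with one fibre in $N$ is, near that fibre, induced by a unique map to $N$.*
2. *The map $\Phi:N\to Y'$, $(z,F)\mapsto(z,\operatorname{Div}F)$, is proper. Over $a=0$ it is the pullback of $M\to P$.*
3. *$N\to A$ has a relative perfect obstruction theory of virtual dimension zero. Over $a=0$ it is the usual one on $M$.*

*Proof.* Let $\mathcal F$ be a family from Lemma 4.2, and let $\mathrm{pr}$ be the projection to $T$. The gerbe is pulled back from $\mathcal X\times\mathbb C^l$. So $\mathcal F$ has an Atiyah class relative to $A$, with the usual relation to obstructions. We use here that [Il, IV.2–3] applies to any ringed topos, and in particular to a gerbe.

As in [HT, §4], the Atiyah class gives a morphism
$$\phi:\big(\tau^{[1,2]}R\,\mathrm{pr}_*R\mathcal Hom(\mathcal F,\mathcal F)\big)^\vee[-1]\longrightarrow\tau^{\ge-1}L_{T/A}.$$
Degrees $0$ and $3$ are removed by the identity and by the trace integrated against the volume form. The source is perfect in degrees $-1,0$ and has rank zero.

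The family is formally universal at a point exactly when $\phi$ induces there a bijection on tangent spaces and an injection on obstruction spaces. This says that the cone of $\phi$ has no cohomology in degrees $\ge-1$, which is an open condition. After shrinking $T$, the family is therefore formally universal everywhere, and $\phi$ is a perfect obstruction theory.

Let $\mathcal G$ be another flat family, over $T'$, with a fibre isomorphic to one of $\mathcal F$. Near the corresponding point of $T'\times_AT$, a minimal free model of $R\,\mathrm{pr}_*R\mathcal Hom(\mathcal G,\mathcal F)$ begins with a map $\mathcal O\to\mathcal O^{\oplus e}$. Its zero locus represents isomorphisms between the two families, up to scalars. This locus projects to $T'$ by a formal isomorphism, hence by a local isomorphism.

So the charts centred on the compact set $K=\{(\sigma(\operatorname{Div}F),0,F):F\in M\}$ glue to a complex space $N$ with property 1. The local families differ by scalars, which do not affect $\phi$. This gives property 3.

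Distinct sheaves in $M$ have no nonzero homomorphisms, and the vanishing of $\operatorname{Hom}$ is an open condition. So distinct points of $K$ have disjoint neighbourhoods. By compactness, we may shrink $N$ around $K$ so that it is Hausdorff.

We have $\Phi^{-1}(\Gamma)=K$. Take a relatively compact neighbourhood $N_1$ of $K$, and put $Y'=Y\setminus\Phi(\partial N_1)$. Replacing $N$ by $N_1\cap\Phi^{-1}(Y')$ makes $\Phi$ proper. Since $M$ is compact, a further shrinking of $Y'$ gives the description over $a=0$. ∎

### 4.3. The moduli space over smooth surfaces

Put $Y_k=Y'\times_{T^*P}\mathbb L_{\beta,k}$, using the maps $\mathrm{res}$ and $\gamma\mapsto\gamma^{0,2}$. This is a manifold, immersed in $Y'$ with codimension $h$. By fact 2 and the vanishing of $H^1(\mathcal O_S)$, it parametrizes twisted line bundles on smooth members of $P$.

If $k<0$, then $|\gamma^+|^2\ge-2k$ is bounded away from zero. So we may shrink $Y'$ until $Y_k$ is empty for all $k<0$.

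A family of rank one torsion-free twisted sheaves on smooth surfaces is uniquely of the form $\mathcal L\otimes I$, where $\mathcal L$ is a twisted line bundle and $I$ is the ideal of a flat family of $n$ points. By Riemann–Roch its character is (1.1) with $m=k+n$. Lemma 4.3 therefore identifies $N|_U$ with an open and closed subspace of
$$\coprod_{0\le n\le m}\operatorname{Hilb}^n(\mathcal S/U)\times_UY_{m-n}.\tag{4.2}$$
We must show that no component is missing.

**Lemma 4.4.** *Let $\mathbb D\to Y'$ be a holomorphic disc sending $0$ into $\Gamma$, with a lift $\mathbb D^*\to Y_k$. After a finite base change, the corresponding family of twisted line bundles has a flat extension over $\mathbb D$. Its central fibre is an untwisted rank one torsion-free sheaf. If $k=0$, then $\gamma_V=0$.*

*Proof.* The pulled-back family $\mathcal S_{\mathbb D}$ is a normal threefold carrying a class $\alpha\in H^2(\mathcal O)$, which vanishes on the central fibre $S_0$. Put $\mathcal S^\circ=\mathcal S_{\mathbb D}\setminus\operatorname{Sing}S_0$ and $\mathcal S^*=\mathcal S_{\mathbb D}\setminus S_0$. After base change, choose a semistable model $f:\mathcal Y\to\mathcal S_{\mathbb D}$ that is an isomorphism over $\mathcal S^\circ$.

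The class $\gamma$ is monodromy invariant and $H^1(S,\mathbb Z)=0$, so $\gamma\in H^2(\mathcal S^*,\mathbb Z)$. By the local invariant cycle theorem, a positive multiple $j\gamma$ extends to a class $\tilde\gamma\in H^2(\mathcal Y,\mathbb Z)$.

The second direct image of $\mathcal O_{\mathcal Y}$ on $\mathbb D$ is locally free [St]. Since $\tilde\gamma^{0,2}=jf^*\alpha$ on the smooth fibres, this equality holds on $\mathcal Y$. So there is a $jf^*\alpha$-twisted line bundle $\mathcal N$ on $\mathcal Y$ of class $\tilde\gamma$.

Since $S_0$ is a principal divisor, the Gysin sequence reads
$$0\to H^2(\mathcal S^\circ,\mathbb Z)\to H^2(\mathcal S^*,\mathbb Z)\to H^1(S_0^{\rm reg},\mathbb Z).$$
The last group is torsion-free. So $\gamma$ itself extends uniquely to $\mathcal S^\circ$, and $\gamma^{0,2}=\alpha$ there.

We obtain an $\alpha$-twisted line bundle $\mathcal L$ on $\mathcal S^\circ$ of class $\gamma$. The group of topologically trivial line bundles is divisible, so we may arrange that $\mathcal L^j\cong\mathcal N|_{\mathcal S^\circ}$.

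Near a point of $\operatorname{Sing}S_0$, trivialize the gerbe and choose a nonzero section of $f_*\mathcal N$. Its $j$-th root in $\mathcal L$ defines a cyclic cover. By the Grauert–Remmert extension theorem, the normalization of this cover extends to a finite normal cover across $\operatorname{Sing}S_0$. An eigensheaf of the extension is coherent, and it agrees with $\mathcal L^{-1}$ up to a divisor supported on the zeros of the section. So $\mathcal L$ has a coherent extension locally.

The direct image of $\mathcal L$ on $\mathcal S_{\mathbb D}$ is therefore coherent and reflexive. It is flat over $\mathbb D$, with torsion-free central fibre of rank one.

Finally, $\tilde\gamma^{0,2}$ vanishes on the central fibre of $\mathcal Y$. So $\gamma_V$ is a real invariant class in $F^1$ of the limit mixed Hodge structure on $V$. Its image in $\mathrm{Gr}^W_2$ is primitive of type $(1,1)$, where the intersection form is definite. If $\gamma_V^2=0$, this image vanishes, and then $\gamma_V\in W_1\cap F^1\cap\overline{F^1}=0$. ∎

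**Lemma 4.5.** *After shrinking $Y'$ around $\Gamma$, the space $N|_U$ is all of (4.2), and $\gamma_V=0$ on $Y_0$.*

*Proof.* We use the main theorems of Schnell [Sc, §1]. Let $\mathcal E$ be the lowest Hodge piece of the Hodge module on $P$ with strict support that extends $V$. For a lattice in $V_{\mathbb Q}$, consider the covering of $U$ formed by its classes of bounded square. Schnell proves that the map from this covering to $\operatorname{Spec}\operatorname{Sym}\mathcal E$ extends to a finite holomorphic map from a normal complex space, in which the covering is dense and open.

By [Sa], $\mathcal E$ is the direct image of the relative canonical bundle of a resolution of $\mathcal S$. So $\mathcal E\subset\pi_*\omega_{\mathcal S/P}=T_P$. Pull Schnell's space back along
$$Y'\to T^*P\to\operatorname{Spec}\operatorname{Sym}\mathcal E.$$
For each $k$ we obtain a complex space $\overline Y_k$, finite over $Y'$, whose part over $U$ is the quotient of $Y_k$ by the torsion classes.

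Fix $n$ and put $k=m-n$. Call a point of $Y_k$ *bad* if the connected fibre $S^{[n]}$ over it is not in $N$. The bad set is open and closed. Suppose that bad points accumulate over $\Gamma$.

By finiteness, a subsequence converges in $\overline Y_k$ and lies in one local irreducible branch at the limit. The part of this branch over $U$ is connected, so it is covered by bad points. Choose a disc in the branch through the limit point, with punctured disc over $U$. After base change, the punctured disc lifts to the bad set.

Apply Lemma 4.4, and multiply the resulting sheaf by the ideal of $n$ disjoint sections through $S_0^{\rm reg}$. This gives a flat family whose central fibre is in $M$. By Lemma 4.3(1), its nearby fibres are in $N$, which is a contradiction.

The same disc argument applies to the open and closed subset of $Y_0$ where $\gamma_V\ne0$. ∎

### 4.4. Proof of Proposition 4.1

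A relative perfect obstruction theory on a morphism of complex analytic spaces defines a relative virtual class, compatible with base change. See [Pa, Definition A.15 and Lemma A.16], which is the analytic form of [BF].

Push this class forward by the proper map $\Phi$. We obtain a class $\vartheta\in H^{2h}(Y')$ supported on $\Phi(N)$. By Lemma 4.3, its restriction to $a=0$ is the pullback of $\operatorname{Div}_*[M]^{\rm vir}\in H^{2h}(P)$. Hence
$$\mathrm{DT}(\beta,m)=\langle\vartheta,\Gamma\rangle.$$

For small $\xi$, choose a small smooth function $a(s)$ with $\mathrm{res}(\sigma(s),a(s),s)=\xi(s)$. These points form a cycle $\Gamma_\xi$, homotopic to $\Gamma$ in $Y'$.

The cycle $\Gamma_\xi$ misses $\Phi(N)$ over $\Delta$. Otherwise some singular $S_s$ carries a rank one $\xi(s)$-twisted sheaf. The double dual of its pullback to $\tilde S_s$ is a twisted line bundle. Pairing with the topological class of this line bundle gives a form $\ell$ that contradicts (G2).

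Over $U$, the space $N$ is the manifold (4.2). It is smooth over $Y_{m-n}$ with fibres $S^{[n]}$, and its obstruction bundle has rank $2n$. For a twisted sheaf $G$ on $S$ there is a triangle
$$R\operatorname{Hom}_S(G,G)\to R\operatorname{Hom}_{X_b}(i_*G,i_*G)\to R\operatorname{Hom}_S(G,G\otimes K_S)[-1].$$
By Serre duality on $S$, the virtual tangent class on a fibre is $T_{S^{[n]}}-\Omega_{S^{[n]}}$, up to trivial summands. So the obstruction bundle has the Chern classes of $\Omega_{S^{[n]}}$ on a fibre. Its Euler number there is $\chi_{\rm top}(S^{[n]})$.

Thus over $U$ the class $\vartheta$, with its support, is the cycle $\sum_n\chi_{\rm top}(S^{[n]})[Y_{m-n}]$. By definition, $Y_k\cdot\Gamma_\xi=\mathrm{NL}_\xi(\beta,k)$. ∎

## 5. Proofs of Theorem A and Corollary C

Proposition 4.1 shows that $\mathrm{DT}(\beta,m)$ vanishes for $m<0$ and depends on $\beta$ only modulo $\Lambda$.

Fix $k_0$. Choose one generic $\xi$ small enough that Proposition 4.1 holds for all $0\le m\le k_0$ and all $\beta$ in a set of representatives of $D$. Göttsche's formula [Gö] is
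$$\sum_n\chi_{\rm top}(S^{[n]})\,q^{n-\chi/24}=\eta(\tau)^{-\chi}.$$
With Proposition 3.2, it shows that $(\eta^\chi Z_\beta)_\beta$ agrees up to order $q^{k_0}$ with some $\Theta^{(k_0)}\in\mathcal M$.

The space $\mathcal M$ is finite-dimensional, so its elements are determined by finitely many coefficients. Hence $\Theta^{(k_0)}$ is independent of $k_0$ for large $k_0$, and $(\eta^\chi Z_\beta)_\beta\in\mathcal M$. Since $\operatorname{rk}V-\chi=-2-\rho$, dividing (3.1) by $\eta^\chi$ proves Theorem A.

By Lemma 4.5, only classes with $\gamma_V=0$ contribute when $m=0$. So $\mathrm{DT}(\beta,0)=0$ for $\beta\notin\Lambda$, and
$$\mathrm{DT}(0,0)=\mathsf t\int_Pc_h(T^*P)=(-1)^h\,\mathsf t\,(h+1).$$
This is the most polar term of $Z$. Corollary C is the leading term of the Rademacher expansion of a modular form of negative weight with this pole. ∎

## 6. Proof of Theorem B

**Lemma 6.1.** *Let $(S,x)$ be an isolated hypersurface singularity of dimension two. Let $f:\tilde S\to S$ be its minimal resolution and $C$ its fundamental cycle. Define ideals $I\subset\mathfrak a$ by*
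$$f_*K_{\tilde S}=\mathfrak a\,\omega_S,\qquad f_*K_{\tilde S}(-C)=I\omega_S.$$
*Then $I\neq\mathfrak a$, and $I$ contains the Jacobian ideal $\mathcal J$. For a family with a simultaneous minimal resolution, the Kodaira–Spencer image in $T^1=\mathcal O/\mathcal J$ lies in $I/\mathcal J$.*

*Proof.* Since $-C$ is $f$-nef, $R^1f_*K_{\tilde S}(-C)=0$. Therefore
$$\dim\mathfrak a/I\ge\chi(K_{\tilde S}|_C)=\tfrac12(K_{\tilde S}\cdot C-C^2)>0.$$

The coordinates $x_1,x_2,x_3$ vanish along $C$, so the forms $dx_i\wedge dx_j$ lie in $K_{\tilde S}(-C)$. These forms generate $\mathcal J\omega_S$. Thus $I$ contains every function $g$ with $f^*g\in\mathcal J\mathcal O_{\tilde S}$.

Suppose that a deformation $G+tg+O(t^2)=0$ has a simultaneous resolution $f_t$. Differentiating the identity $(G+tg+\cdots)\circ f_t=0$ gives $f^*g\in\mathcal J\mathcal O_{\tilde S}$. ∎

Let $X\subset\mathbb P$ be a general member of one of the families, with degrees $d_i\ge2$. Let $x_0,\dots,x_h$ be the variables of weight one. It is standard that $X$ is smooth, lies in the smooth locus $\mathbb P^\circ$, and has $\operatorname{Pic}X=\mathbb Z\,\mathcal O(1)$. So all members of $|\mathcal O(1)|$ are integral.

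Each $\mathcal O(d_i)$ is globally generated on $\mathbb P^\circ$. By Bertini's theorem, the general member of $|\mathcal O(1)|$ is smooth, and the base scheme is empty or smooth of codimension $h+1$. So every member is smooth along the base scheme.

Every member $S$ has isolated singularities. Indeed, along a singular curve, the differential of its linear equation would be a nowhere zero section of the conormal bundle $\bigoplus\mathcal O(1-d_i)$ of $X$. That bundle is negative.

**Reduction to the space of surfaces.** Put $\delta(S)=h-p_g(\tilde S)$. We must show that the singular members with a given value of $\delta$ have codimension greater than $\delta$.

Locally on $P$, change coordinates so that the hyperplane is $x_0=0$. Restricting the equations gives a smooth map from the space of pairs $(X,S)$ onto an open set $\mathcal P$ of equations for surfaces in this hyperplane. It suffices to prove the codimension bound in $\mathcal P$. It then holds in the space of pairs, and hence for general $X$.

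The bound is clear for $\delta=0$. Take a smooth stratum of $\mathcal P$ with a simultaneous minimal resolution and with $\delta>0$, and let $S$ be a surface in it. Put
$$\mathcal A=\bigoplus_x\mathcal O_{S,x}/I_x,$$
where the sum is over the non-rational singular points.

Choose an affine chart $x_1=1$ containing these points. Let $W_j\subset\mathcal A$ be the image of the polynomials of weighted degree at most $j$. Since $\omega_S=\mathcal O_S(1)$, the number $\delta$ is the dimension of the image of $W_1$ in $\bigoplus\mathcal O_{S,x}/\mathfrak a_x$. By Lemma 6.1,
$$\delta\le\dim W_1,\qquad\delta<\dim\mathcal A.\tag{6.1}$$

A variation $(g_i)$ of the equations maps through $T^1$ to an element $\sum\lambda_ig_i\in\mathcal A$, where the $\lambda_i$ generate the unit ideal. By Lemma 6.1, the tangent space of the stratum lies in the kernel of this map.

A general linear combination $\lambda$ of the $\lambda_i$ is a unit. The image of the map contains $\lambda W_d$, where $d=\min d_i$. So the stratum has codimension at least $\dim W_d$.

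Suppose that $\dim W_d\le\delta$. Then $W_1=W_2=\dots=W_d$, of dimension $\delta$. So $W_1$ is a subalgebra of $\mathcal A$ containing all variables of weight at most $d$. In every family except $X_{6,2}$, these are all the variables. Hence $W_1=\mathcal A$, which contradicts (6.1).

**The family $X_{6,2}$.** It remains to show that the weight one variables generate $\mathcal A$ in this case too. Here $X$ is a double cover $y^2=f_6(x)$ of a smooth quadric threefold, branched along a smooth surface. A hyperplane section of the quadric is smooth or is a cone with one node. Over a smooth point of this section, $y\in\mathcal J\subset I$. So it suffices to show that $S$ has only rational singularities over a node.

If the node is not on the branch surface, they are $A_1$ points. Otherwise $S$ has local equation $g(y^2,u_2,u_3)=0$, where $g(u_1,u_2,u_3)$ has a nondegenerate critical point. The restriction of its Hessian to $u_1=0$ has rank two or one.

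In rank two, the isolated singularity is of type $A$. In rank one, splitting off a square leaves a cubic term $c\,y^2u_3+c'u_3^3$ with $c\ne0$. This is not a cube, so the singularity is of type $D$. ∎
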